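\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[round,comma,authoryear]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\hfill$\blacksquare$\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{On the Uniform Oracle Property of Convex Penalized Least Squares Estimators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The `oracle' property of the adaptive LASSO does not hold uniformly in the parameter (\citealp{ps09}). Its uniform counterpart is an oracle inequality. Subset selection and model averaging satisfy such inequalities for arbitrary regressors, whereas the known results for convex criteria need conditions of restricted eigenvalue type. We show that convexity does not make these conditions necessary. For every $n\times k$ matrix $X$ there is a matrix $A$, depending only on $X$, such that the ordinary LASSO with regressors $XA$ satisfies an oracle inequality with leading constant one. The remainder for $s$ nonzero coefficients is $(2+o(1))\sigma^2s\log(k/s)$ as $k/s\to\infty$, which is the minimax risk under orthogonal design. A version of the result holds for any countable collection of affine models, with constants that no convex penalty can improve. We further show that any countable family of nonexpansive estimators is matched by one convex penalty, up to a constant factor and the usual logarithmic cost. Finally, we determine the minimax risk of convex penalization over an arbitrary parameter set up to a constant factor. The penalties come from optimal transport and a minimax argument. We do not claim that they can be computed efficiently.

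\textit{MSC 2020 subject classification}. Primary 62J07, 62C20, 62J05; secondary 49Q22.

\textit{Key words and phrases}. Penalized least squares, LASSO, adaptive LASSO, oracle inequality, model selection, restricted eigenvalue, optimal transport.
\end{abstract}

\section{Introduction}

Penalized least squares estimators are meant to perform almost as well as least squares would if the relevant regressors were known. The LASSO of \citet{tib96} pursues this aim with a convex criterion. Its fitted values are therefore a nonexpansive function of the data, in contrast to those of subset selection, whose instability was emphasized by \citet{bre96}. \citet{zou06} reweighted the LASSO in order to combine a convex optimization problem with the `oracle' property of \citet{fl01}. \citet{ps09} then showed that this property of the adaptive LASSO is an artefact of holding the parameter fixed: it fails to be uniform even for orthogonal regressors. \citet{lp08} reach the same verdict for all estimators that select consistently.

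What can hold uniformly is an oracle inequality in the sense of \citet{dj94} and \citet{fg94}. With $k$ regressors and $s$ nonzero coefficients, it bounds the squared prediction error by a multiple of $\sigma^2s\log(ek/s)$, whatever the size of the coefficients. Complexity-penalized subset selection (\citealp{bm01}) and exponential weighting (\citealp{lb06,rt11}) attain this bound for every design. For the LASSO and its convex relatives the bound is known under restricted eigenvalue or compatibility conditions (\citealp{brt09,blt18}).

For the usual penalties these conditions cannot simply be dropped. There are designs on which the LASSO misses the bound by a power of the sample size (\citealp{dhl17}), and the same is true for convex penalties that are separable in the coordinates (\citealp{zwj17}). \citet{bel18} shows that a compatibility constant governs the bias of convex estimators at large signals. For Gaussian regressors, \citet{kkmr21} give covariance matrices for which preconditioning the LASSO does not help. This raises a basic question. Is there, for every design, \emph{any} convex penalty with the uniform oracle property?

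We answer this question affirmatively. The penalty can even be taken to be a polyhedral norm. The estimator is then an ordinary LASSO, applied to finitely many linear combinations of the regressors that are chosen without looking at the response. To first order, its risk bound for an arbitrary design equals the minimax risk of all estimators for the orthogonal design. We derive this from a theorem on arbitrary collections of affine models, whose constants are optimal among convex penalties.

Two further results describe the reach of convex penalization in general. The first says that the class of convex penalized estimators is closed under model selection, up to a constant factor. As an application we obtain a norm that recovers simultaneously sparse and low-rank matrices from a nearly minimal number of measurements. \citet{ojfeh15} showed that combinations of the usual norms cannot do this. The second result expresses the minimax risk of convex penalization over any parameter set through a selection bias.

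The main idea is to transport the \emph{error} distribution onto a prior for the mean, and to use the conjugate of the transport potential (\citealp{bre91,aha98}) as the penalty. A minimax argument then removes the prior. Several ingredients are taken from earlier work. The distance of the error to the subdifferential is a standard measure of performance (\citealp{crpw12,oh16}). Enlarging the set of regressors by linear combinations was proposed by \citet{kkmr23}, whose main concern is fast computation when the covariance matrix has few outlying eigenvalues. \citet{gs24} use a different transport problem for denoising, in which the distribution of the estimator is matched to the prior. The projection problem in Section \ref{imposs} is that of \citet{gj20}. Gaussian transport cells are combined with Caffarelli's contraction theorem, for another purpose, in \citet{hst26}.

Ours are existence results. We have no bound on the number of linear combinations, and nothing here conflicts with the computational lower bound of \citet{zwj14}.

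Section \ref{model} fixes the setting. Oracle inequalities for collections of models and for the LASSO are given in Sections \ref{affine} and \ref{lasso}. Section \ref{combine} treats general families of estimators, Section \ref{remarks} collects some remarks, and Section \ref{imposs} contains the lower bounds. Section \ref{concl} concludes. The proofs are in the appendix.

\section{The Model and the Estimators\label{model}}

We observe
\begin{equation}\label{mod}
Y=\mu+u,\qquad u\sim N(0,\sigma^2I_n),
\end{equation}
where $\mu\in\R^n$ is unknown. In linear regression $\mu=X\theta$ for an $n\times k$ matrix $X$. We do not require the linear model to be correct, and we place no restriction on $n$, $k$ or the rank of $X$.

A \emph{convex penalty} is a nonrandom, proper, lower semicontinuous convex function $g:\R^n\to\R\cup\{\infty\}$. The associated estimator $\hat\mu_g$ is the unique minimizer over $v\in\R^n$ of
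\begin{equation}\label{crit}
\|Y-v\|^2+2g(v).
\end{equation}
The fitted values of the LASSO, the group LASSO and ridge regression are of this form. An estimator $f(Y)$ is \emph{nonexpansive} if $\|f(y)-f(y')\|\le\|y-y'\|$ for all $y,y'$. Every $\hat\mu_g$ is nonexpansive. The risk of an estimator is
\[
R(f,\mu)=E_\mu\|f(Y)-\mu\|^2 .
\]
All bounds below are finite-sample bounds.

\section{Theoretical Analysis}

\subsection{An oracle inequality for arbitrary collections of models\label{affine}}

Let $V_m$, $m\in\mathcal M$, be finitely or countably many affine subspaces of $\R^n$, and let $d_m=\dim V_m$. As usual in model selection, each model carries a weight $x_m\ge0$, and $e^{-x_m}$ plays the part of a prior probability.

\begin{theorem}\label{thm:affine}
Suppose that $\Delta=\sum_m(1+d_m^{1/2})e^{-x_m}$ is finite. Then there is a convex penalty $g$ such that, for every $\mu\in\R^n$,
\begin{equation}\label{oracle}
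R(\hat\mu_g,\mu)\le\min_{m\in\mathcal M}\Big\{\dist(\mu,V_m)^2+\sigma^2\big(2d_m+2\sqrt{d_mx_m}+2x_m\big)\Big\}+\sigma^2\Delta .
\end{equation}
\end{theorem}

The bound involves neither the angles between the models nor the size of $\mu$. For comparison, exponential weighting has the remainder $d_m+4x_m$ when $\sum_me^{-x_m}\le1$ (\citealp{lb06}). Theorem \ref{thm:lower} will show that none of the three factors $2$ in (\ref{oracle}) can be lowered for convex penalties.

Models of dimension zero are allowed. If an arbitrary set $\Theta\subset\R^n$ is covered by $N$ balls of radius $\varepsilon$, we may take the centers as models and put $x_m=\log N$. Some convex penalty then has risk at most $\varepsilon^2+\sigma^2(2\log N+1)$ on $\Theta$, even if $\Theta$ is far from convex.

\subsection{The LASSO under arbitrary design\label{lasso}}

\subsubsection{Nonstochastic regressors}

For a $k\times J$ matrix $A$ and $\lambda>0$, let $\hat\theta_\lambda=A\hat c$, where $\hat c$ is any minimizer of
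\begin{equation}\label{alasso}
\|Y-XAc\|^2+2\lambda\|c\|_1,\qquad c\in\R^J.
\end{equation}
The adaptive LASSO is of this form with a diagonal matrix $A$ that depends on $Y$. Our matrix $A$ is rectangular and depends on $X$ alone. For $0\le s\le k$ put
\[
x(s)=\log\binom ks+2\log(s+1),\qquad B(s)=2s+2\sqrt{s\,x(s)}+2x(s)+4 .
\]
Uniformly in $s\geq1$, we have $B(s)=(2+o(1))\,s\log(k/s)$ as $k/s\to\infty$.

\begin{theorem}\label{thm:lasso}
For every $n\times k$ matrix $X\neq0$ there are an integer $J$ and a $k\times J$ matrix $A$ with the following properties. Let $\sigma>0$, $\mu\in\R^n$ and $\theta\in\R^k$ be arbitrary, and let $s$ be the number of nonzero components of $\theta$.
\begin{enumerate}
\item For every $\lambda\ge\sigma$,
\[
E_\mu\|X\hat\theta_\lambda-\mu\|^2\le\|X\theta-\mu\|^2+\lambda^2B(s).
\]
\item For every $t>0$, with probability at least $1-e^{-t^2/2}$,
\[
\|X\hat\theta_\lambda-\mu\|^2\le\|X\theta-\mu\|^2+\big(\lambda B(s)^{1/2}+\sigma t\big)^2\quad\text{for all }\lambda\ge\sigma .
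\]
\end{enumerate}
\end{theorem}

For orthogonal regressors, the minimax risk over vectors with $s$ nonzero components is $(2+o(1))\sigma^2s\log(k/s)$ (\citealp{djhs92}). Thus, to first order, no design is harder for the estimator (\ref{alasso}) with $\lambda=\sigma$ than the orthogonal design is for the best estimator. The same $A$ and $\lambda$ serve for all $s$. Since part 2 holds for all $\lambda\geq\sigma$ at once, it also covers a tuning parameter that is a data-dependent upper bound for $\sigma$.

\subsubsection{Gaussian regressors}

For Gaussian regressors the matrix $A$ can be chosen from the population covariance matrix. The square-root form of the criterion then needs no tuning, and no assumption on the distribution of the errors.

\begin{theorem}\label{thm:random}
For every positive semidefinite $k\times k$ matrix $\Omega\ne0$ there is a matrix $A$ with the following property. Let $Y=X\theta+u$, where the $n$ rows of $X$ are independent $N(0,\Omega)$ vectors, $u$ is independent of $X$, and $\theta$ has $s$ nonzero components. Let $\hat\theta=A\hat c$, where $\hat c$ minimizes $\|Y-XAc\|+\|c\|_1$. If $t>0$ and $\kappa=B(s)^{1/2}+t$ satisfy $\kappa^2<n-2$, then
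\[
\|\Omega^{1/2}(\hat\theta-\theta)\|\le\frac{2\kappa\|u\|}{n-2-\kappa^2}
\]
with probability at least $1-e^{-t^2/2}$.
\end{theorem}

In particular, if $u=0$ and $\Omega$ is nonsingular, then $(2+o(1))s\log(k/s)$ observations suffice for exact recovery, however large the condition number of $\Omega$ may be.

\subsection{Combining arbitrary nonexpansive estimators\label{combine}}

Theorem \ref{thm:affine} compares $\hat\mu_g$ with projections onto affine subspaces. At the price of a constant factor, the projections can be replaced by any nonexpansive estimators. Examples are LASSO or ridge estimators with different tuning parameters, least squares estimators under different convex constraints, and linear smoothers of norm at most one.

\begin{theorem}\label{thm:combine}
There is an absolute constant $C$ with the following property. Let $f_m$, $m\in\mathcal M$, be finitely or countably many nonexpansive estimators, and suppose that $\sum_me^{-x_m}\le1$. Then there is a convex penalty $g$ such that
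\[
R(\hat\mu_g,\mu)\le C\inf_{m\in\mathcal M}\big\{R(f_m,\mu)+\sigma^2x_m\big\}\qquad\text{for every }\mu\in\R^n .
\]
\end{theorem}

The proof gives $C=10^5$, and we have not tried to optimize this value. The case of a single estimator is already of interest: every nonexpansive estimator is matched at every $\mu$, up to the factor $C$, by a convex penalized one.

As an application, consider $p\times p$ matrices of rank $r$ with $s$ nonzero rows and columns. They have of order $rs$ free parameters. Yet combinations of the $\ell_1$-norm and the nuclear norm need of order $\min(s^2,rp)$ Gaussian measurements to recover them (\citealp{ojfeh15}). The norms of \citet{rov14} close this gap for certain matrices of rank one. One norm closes it for all matrices, up to a logarithm.

\begin{corollary}\label{cor}
There are an absolute constant $C'$ and, for every $p$, a norm $\|\cdot\|_\circ$ on $\R^{p\times p}$ with the following properties. Let $1\le r\le s\le p$, and let $\mu$ have rank at most $r$ and at most $s$ nonzero rows and columns. Put $D=C'(rs+s\log(ep/s))$.
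\begin{enumerate}
\item The penalty $\sigma\|\cdot\|_\circ$ has risk at most $\sigma^2D$ at $\mu$.
\item Suppose that $N$ independent standard Gaussian linear functionals of $\mu$ are observed, where $N-2>(D^{1/2}+t)^2$ and $t>0$. With probability at least $1-e^{-t^2/2}$, $\mu$ is the unique matrix of least norm that is consistent with them.
\end{enumerate}
\end{corollary}

\subsection{Some remarks\label{remarks}}

\begin{remark}\normalfont
The estimator (\ref{alasso}) need not be sparse in the original regressors, but it is sparse in the new ones. Suppose that $\mu=X\theta$ and $\lambda=2\sigma$. The proof of Theorem \ref{thm:lasso} shows that the degrees of freedom $E\ip{u}{X\hat\theta_\lambda}/\sigma^2$ are at most $B(s)$. By \citet{tt12}, they equal the expected rank of the selected columns of $XA$.
\end{remark}

\begin{remark}\normalfont
Part 1 of Theorem \ref{thm:lasso} is proved by bounding the loss by a convex function of $u$. It therefore holds, with the same $A$, whenever $u$ is dominated by $N(0,\sigma^2I_n)$ in the convex order. This includes centered Gaussian errors with covariance matrix at most $\sigma^2I_n$, and independent centered errors bounded by $\sigma(2/\pi)^{1/2}$.
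\end{remark}

\begin{remark}\normalfont
Our estimators do not have the pointwise `oracle' property, in agreement with \citet{ps09}. Already in one dimension, a nonexpansive map that vanishes on $[-\lambda,\lambda]$ shrinks every larger observation by at least $\lambda$. A nonrandom convex penalty thus pays for selection at all large parameter values, and cannot confine the cost to a shrinking neighborhood of zero.
\end{remark}

\subsection{Impossibility results for convex penalties\label{imposs}}

We first show that the constants in Theorem \ref{thm:affine} are optimal. Let $\chi_d$ denote the length of a standard normal vector in $\R^d$.

\begin{theorem}\label{thm:lower}
Let $V_1,\dots,V_N$ be mutually orthogonal linear subspaces of dimension $d\ge1$. Suppose that a nonexpansive estimator has risk at most $\sigma^2Q$ on their union. Then $Q\ge d$ and
\begin{equation}\label{lower}
Q\ge N\,E\big(\chi_d-\sqrt{Q-d}\big)_+^2 .
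\end{equation}
Consequently, with $x=\log N$:
\begin{enumerate}
\item $Q\ge(2-o(1))d$ if $d\to\infty$ and $N\to\infty$;
\item $Q\ge2d+(2-o(1))\sqrt{dx}$ if $d\to\infty$, $x/\log d\to\infty$ and $x/d\to0$;
\item $Q\ge(2-o(1))x$ if $x/d\to\infty$.
\end{enumerate}
\end{theorem}

For any $N$ subspaces of dimension $d$, Theorem \ref{thm:affine} gives the upper bound $2d+2\sqrt{dx}+2x+1+\sqrt d$. Orthogonal models are therefore asymptotically least favorable, both when $N\to\infty$ with $x=o(d)$ and when $d=o(x)$. In the first case convexity costs exactly a factor of two, since exponential weighting has risk $(1+o(1))\sigma^2d$.

We now turn to an arbitrary nonempty set $\Theta\subset\R^n$. Take points $\mu_1,\dots,\mu_N\in\Theta$ and positive probabilities $p_1,\dots,p_N$. Consider all randomized rules $I$ that look at the error vector $u$ and select the index $i$ with overall probability $p_i$. Such a rule produces the selection biases $b_i=E(u\mid I=i)$. Let $(b_i^*)$ be the attainable biases that best imitate the signal, that is, that minimize $\sum_ip_i\|\mu_i-b_i\|^2$. [The minimizer exists and is unique; see the appendix.] Define
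\[
\mathcal S(\Theta)=\sup\sum_ip_i\|b_i^*\|^2 ,
\]
where the supremum is over all choices of $N$, the points and the probabilities.

\begin{theorem}\label{thm:char}
There is an absolute constant $c>0$ such that, for every nonempty $\Theta\subset\R^n$,
\[
c\,\mathcal S(\Theta)\le\inf_f\sup_{\mu\in\Theta}R(f,\mu)\le\inf_g\sup_{\mu\in\Theta}R(\hat\mu_g,\mu)\le3\,\mathcal S(\Theta).
\]
Here $f$ ranges over all nonexpansive estimators and $g$ over all convex penalties.
\end{theorem}

The theorem shows that convexity can be very costly. Take $\Theta=\{-T,T\}^n$ with $T\ge\sigma$ and equal probabilities. The best rule selects according to the signs of the components of $u$, so that $\mathcal S(\Theta)\ge2n\sigma^2/\pi$. The minimax risk over all estimators, however, tends to zero as $T\to\infty$.

\section{Conclusion\label{concl}}

The pointwise `oracle' property is misleading, but a uniform version of it is attainable by convex penalization for every design. An ordinary LASSO suffices, provided that it is applied to suitable linear combinations of the regressors. Restricted eigenvalue conditions thus reflect the choice of a particular penalty. For selection among affine models, convexity itself costs a factor of two on the dimension. For a general parameter set, its cost is described by the selection bias $\mathcal S(\Theta)$.

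Our construction is not explicit. We do not know whether the number $J$ in Theorem \ref{thm:lasso} can be made polynomial in $k$, even with a weaker remainder. Any proof that it cannot must use the size of the penalty, since convexity and stability alone are no obstacle.

\appendix
\section{Appendix}

By rescaling we take $\sigma=1$, except where $\sigma$ is displayed. We write $\gamma$ for the standard normal distribution on the Euclidean space at hand, and $Z$ for a vector with this distribution. For a set $F$ put
\[
\delta(F)=\big(E\dist(Z,F)^2\big)^{1/2},\qquad\delta(\emptyset)=\infty .
\]
For a closed convex set $K$, let $h_K(v)=\sup_{z\in K}\ip zv$ and $F_K(v)=\{z\in K:\ip zv=h_K(v)\}$. The face $F_K(v)$ is the subdifferential of $h_K$ at $v$, and $F_K(0)=K$. The Frobenius norm is $\|\cdot\|_F$. We use the following known facts.

\begin{enumerate}
\item[(F1)] The maps $Y\mapsto\hat\mu_g$ are exactly the nonexpansive gradients of convex functions on $\R^n$ (\citealp{mor65}). We call them proximal maps.
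\item[(F2)] For every Borel set $F$, $\delta(F)^2\le2\log(1/\gamma(F))$. This is the transportation inequality of \citet{tal96}, applied to $\gamma$ conditioned on $F$.
\item[(F3)] A distribution with a log-concave density with respect to $\gamma$ is the distribution of $T(Z)$ for a proximal map $T$ (\citealp{caf00}).
\item[(F4)] A Lipschitz map $T$ satisfies the Poincar\'e inequality $E\|T(Z)-ET(Z)\|^2\le E\|DT(Z)\|_F^2$. A real $1$-Lipschitz function of $Z$ exceeds its mean by more than $t$ with probability at most $e^{-t^2/2}$.
\item[(F5)] Let $G$ be a standard normal matrix with $l$ rows and let $\psi$ be continuous. Then (\citealp{gor88})
\[
E\min_{\|e\|=1}\{\|Ge\|+\psi(e)\}\ge E\chi_l+E\min_{\|e\|=1}\{\ip Ze+\psi(e)\}.
\]
\end{enumerate}

We also need a standard inequality. Let $\zeta\in\partial g(v)$ and $\hat\mu=\hat\mu_g$. Since $Y-\hat\mu\in\partial g(\hat\mu)$, monotonicity of the subdifferential gives
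\begin{equation}\label{mono}
\ip{\hat\mu-\mu}{\hat\mu-v}\le\ip{u-\zeta}{\hat\mu-v}.
\end{equation}
Twice the left-hand side equals $\|\hat\mu-\mu\|^2+\|\hat\mu-v\|^2-\|v-\mu\|^2$. Twice the right-hand side is at most $\|u-\zeta\|^2+\|\hat\mu-v\|^2$. Hence
\begin{equation}\label{basic}
\|\hat\mu_g-\mu\|^2\le\|v-\mu\|^2+\dist(u,\partial g(v))^2\qquad\text{for every }v .
\end{equation}

\begin{proposition}\label{prop:minimax}
Let $\Theta\subset\R^n$ be nonempty and let $\varrho:\Theta\to[0,\infty)$. Suppose that for every finitely supported prior $(\mu_i,p_i)$ on $\Theta$ there is a proximal map $f$ with $\sum_ip_iR(f,\mu_i)\le\sum_ip_i\varrho(\mu_i)$. Then there is a proximal map $f$ with $R(f,\mu)\le\varrho(\mu)$ for all $\mu\in\Theta$.
\end{proposition}

\begin{proof}
By (F1), the class $\mathcal P$ of proximal maps is convex and closed under locally uniform convergence. For a nonempty finite $S\subset\Theta$ and $\varepsilon>0$, let
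\[
\mathcal P_{S,\varepsilon}=\{f\in\mathcal P:R(f,\cdot)\le\varrho+\varepsilon\text{ on }S\}.
\]
Since the risk is convex in $f$, the set of $y\in\R^S$ with $y\ge R(f,\cdot)-\varrho$ for some $f\in\mathcal P$ is convex. Suppose it did not meet the orthant $\{y<\varepsilon\}$. A separating hyperplane would then give a prior on $S$ under which $R(f,\cdot)-\varrho$ has mean at least $\varepsilon$ for all $f\in\mathcal P$, contrary to the assumption. Hence $\mathcal P_{S,\varepsilon}$ is nonempty.

It is closed by Fatou's lemma. It is compact by the Arzel\`a--Ascoli theorem, because $\|f(\mu)-\mu\|\le R(f,\mu)^{1/2}+n^{1/2}$. The sets $\mathcal P_{S,\varepsilon}$ have the finite intersection property, and so they have a common element.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:affine}]
Write $b(d,x)=2d+2\sqrt{dx}+2x$. The minimum in (\ref{oracle}) is attained, since only finitely many $x_m$ lie below any given bound. By Proposition \ref{prop:minimax} it suffices to prove (\ref{oracle}) on average over a finitely supported prior.

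Project each support point onto a model that attains the minimum. This gives distinct points $v_1,\dots,v_N$ with positive probabilities $p_1,\dots,p_N$. Among the models used for $v_i$, let $m(i)$ be one with the smallest $b(d_m,x_m)$. By (\ref{basic}), it is enough to find $g$ with
\begin{equation}\label{goal}
\sum_ip_i\,\delta(\partial g(v_i))^2\le\sum_ip_i\,b(d_{m(i)},x_{m(i)})+\Delta .
\end{equation}

\emph{Step 1: the penalty.} For $c\in\R^N$ let $\varphi(z)=\max_i(\ip z{v_i}-c_i)$, and let $C_i$ be the set on which the index $i$ attains this maximum. Distinct cells overlap in null sets. Hence $L(c)=E\varphi(Z)+\sum_ip_ic_i$ is differentiable, with partial derivatives $p_i-\gamma(C_i)$. The function $L$ is unchanged if a constant is added to all $c_i$, and $L(c)\ge\sum_ip_ic_i$ when $\min_ic_i=0$. It therefore has a minimizer. We fix $c$ to be such a minimizer, so that $\gamma(C_i)=p_i$.

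Let $g$ be the convex conjugate of $\varphi$. For $z\in C_i$ we have $v_i\in\partial\varphi(z)$, and thus $C_i\subset\partial g(v_i)$.

\emph{Step 2: the cells of one model.} Fix a model $m$ that occurs among the $m(i)$, and put
\[
d=d_m,\qquad W=\bigcup_{m(i)=m}C_i,\qquad q=\gamma(W),\qquad\ell=\log(1/q).
\]
Write $z=(z_1,z_2)$, where $z_1\in\R^d$ is the component parallel to $V_m$ and $z_2$ is orthogonal to it. Differences of points of $V_m$ are parallel to $V_m$. Hence the maximizer of $\ip z{v_i}-c_i$ among the indices with $m(i)=m$ depends on $z_1$ only. For almost every $z_1$ it is unique; call it $i(z_1)$.

For such $z_1$, the section $W(z_1)=\{z_2:(z_1,z_2)\in W\}$ coincides with the section of the single cell $C_{i(z_1)}$, and the other cells of this model have empty sections. Let $a(z_1)=\gamma(W(z_1))$. By (F2),
\[
\delta(C_{i(z_1)})^2\le\delta\big(\{z_1\}\times W(z_1)\big)^2\le d+\|z_1\|^2+2\log(1/a(z_1)).
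\]
Moreover, $p_i$ is the integral of $a$ over $\{i(z_1)=i\}$ with respect to $\gamma$. Therefore
\[
\sum_{m(i)=m}p_i\,\delta(C_i)^2\le qd+\int_{a>0}a\,\big(\|z_1\|^2+2\log(1/a)\big)\,d\gamma(z_1).
\]

Let $\tau>1$. Since $a\le1$, the bracket is at most $2\tau\log(e^{\|z_1\|^2/(2\tau)}/a)$. Jensen's inequality for the probability measure $a\,d\gamma/q$ bounds the integral by
\[
2\tau q\log\Big(\frac1q\int e^{\|z_1\|^2/(2\tau)}d\gamma\Big)
=q\Big(2\tau\ell+\tau d\log\frac{\tau}{\tau-1}\Big)
\le q\Big(2\tau\ell+d+\frac{d}{2(\tau-1)}\Big).
\]
Taking the infimum over $\tau$ gives
\begin{equation}\label{onemodel}
\sum_{m(i)=m}p_i\,\delta(C_i)^2\le q\,b(d,\ell).
\end{equation}

\emph{Step 3: change of weights.} If $\ell\le x_m$, then $b(d,\ell)\le b(d,x_m)$. Otherwise write $\ell=x_m+y$ with $y>0$. Then
\[
q\big(b(d,\ell)-b(d,x_m)\big)\le e^{-x_m}e^{-y}\big(2\sqrt{dy}+2y\big)\le e^{-x_m}(\sqrt d+1).
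\]
Summing (\ref{onemodel}) over $m$ now yields (\ref{goal}).
\end{proof}

The next two propositions turn a convex penalty into a polyhedral norm. The first is close to the large-signal arguments of \citet{oh16} and \citet{bel18}.

\begin{proposition}\label{prop:ray}
Let $f$ be nonexpansive, and let $K$ be the closed convex hull of the range of $H(y)=y-f(y)$. Then $\delta(F_K(v))^2\le\sup_{t>0}R(f,tv)$ for every $v$.
\end{proposition}

\begin{proof}
Since $f$ is nonexpansive, $H$ is monotone. Thus
\[
\ip{H(tv+z)-H(y)}{tv+z-y}\ge0\qquad\text{for all }t,y,z.
\]
Divide by $t$ and let $t\to\infty$ through the integers. Every limit point $\zeta$ of $H(tv+z)$ lies in $K$ and satisfies $\ip\zeta v\ge\ip{H(y)}v$ for all $y$. Hence $\zeta\in F_K(v)$. Because $f(tv+z)-tv=z-H(tv+z)$, we obtain
\[
\liminf_{t\to\infty}\|f(tv+z)-tv\|\ge\dist(z,F_K(v)).
\]
Fatou's lemma completes the proof.
\end{proof}

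\begin{proposition}\label{prop:poly}
Let $U$ be a linear subspace, and let $K$ be a nonempty compact convex subset of a translate of $U$. Let $V_1,\dots,V_N$ be linear subspaces of $U$, and suppose that $\delta(F_K(v))\le\beta_m$ for all $m$ and $v\in V_m$. Then for every $\varepsilon>0$ there is a polytope $P$ in the same translate of $U$ such that:
\begin{enumerate}
\item $K$ lies in the interior of $P$ relative to this translate, and $P$ lies within distance $\varepsilon$ of $K$;
\item $\delta(F_P(v))\le\beta_m+\varepsilon$ for all $m$ and $v\in V_m$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on $\dim U$. If $\dim U=0$, take $P=K$.

Otherwise let $w\in U$ be a unit vector and put $K_w=F_K(w)$. This set lies in a translate of $U\cap w^\perp$. Suppose that $w\in V_m$ and $v\in V_m\cap w^\perp$. If $z_t\in F_K(w+tv)$ with $t>0$ and $y\in K_w$, then $\ip{z_t-y}{w+tv}\ge0\ge\ip{z_t-y}w$, and so $\ip{z_t-y}v\ge0$. Hence all limit points of $z_t$ as $t\downarrow0$ lie in $F_{K_w}(v)$. Fatou's lemma gives $\delta(F_{K_w}(v))\le\beta_m$.

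Choose $\alpha\in(0,1]$, depending on $w$, such that $\ip wv\le1-\alpha$ for all unit vectors $v$ in those $V_m$ that do not contain $w$. Put $\eta=\varepsilon\alpha/4$. Apply the induction hypothesis to $K_w$ and the subspaces $V_m\cap w^\perp$ with $w\in V_m$, with accuracy $\eta$. This gives a polytope $P'_w$ on which $\ip\cdot w$ is constant. Its faces $F_{P'_w}(v)$ therefore do not change when a multiple of $w$ is added to $v$. The translate $P_w=P'_w+(\varepsilon/2+\eta)w$ thus satisfies
\begin{equation}\label{goodpiece}
\delta(F_{P_w}(v))\le\beta_m+\varepsilon\qquad\text{whenever }v,w\in V_m .
\end{equation}
Furthermore, $h_{P_w}(w)>h_K(w)+\varepsilon/2$, and for all unit vectors $v\in U$,
\begin{equation}\label{support}
h_{P_w}(v)\le h_K(v)+2\eta+(\varepsilon/2)\ip wv .
\end{equation}

The open sets $\{v:h_{P_w}(v)>h_K(v)+\varepsilon/2\}$ cover the unit sphere of $U$. Take a finite subcover, and let $P$ be the convex hull of the corresponding $P_w$. On this sphere $h_K+\varepsilon/2<h_P\le h_K+\varepsilon$. This proves assertion 1, and also assertion 2 for $v=0$.

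Now let $v\in V_m$ be a unit vector. For some $w$ in the subcover, $h_{P_w}(v)=h_P(v)>h_K(v)+\varepsilon/2$. By (\ref{support}) and the choice of $\eta$, this forces $w\in V_m$. Since $F_P(v)\supset F_{P_w}(v)$, assertion 2 follows from (\ref{goodpiece}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lasso}]
Let $U$ be the column space of $X$, and let $Z$ be standard normal on $U$. Apply Theorem \ref{thm:affine} in $U$ to the spans of all subsets of columns, giving the weight $x(s)$ to subsets of size $s$. Here
\[
\Delta\le\sum_{s\ge0}(1+\sqrt s)(s+1)^{-2}<3.5 .
\]
Proposition \ref{prop:ray} gives a closed convex set $K\subset U$ with $\delta(F_K(X\theta))^2\le B(s)-1/2$ whenever $\theta$ is supported in a set of size $s$. These faces are in particular nonempty. Hence $h_K$ is finite at the columns of $X$ and their negatives, and $K$ is compact.

Proposition \ref{prop:poly}, with $\varepsilon$ small enough, gives a polytope $P$ with nonempty interior in $U$ and
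\begin{equation}\label{faces}
\delta(F_P(X\theta))^2\le B(s)
\end{equation}
for all such $s$ and $\theta$. We may replace $P$ by the symmetric polytope $(P-P)/2$. Indeed, its face at $v$ is $(F_P(v)-F_P(-v))/2$, and the distance of $z$ from this set is at most
\[
\tfrac12\dist(z,F_P(v))+\tfrac12\dist(-z,F_P(-v)),
\]
so (\ref{faces}) is preserved.

Now $h_P$ is a norm on $U$ whose unit ball is a polytope. Choose $A$ so that the columns of $XA$ are the vertices of this ball. Then $h_P(v)=\min\{\|c\|_1:XAc=v\}$ for $v\in U$. Consequently $X\hat\theta_\lambda=\hat\mu_g$, where $g=\lambda h_P$ on $U$ and $g=\infty$ elsewhere.

Put $F=F_P(X\theta)$, so that $\partial g(X\theta)=\lambda F+U^\perp$. Let $\sigma Z$ be the projection of $u$ onto $U$, and put $\xi=\dist(Z,F)$. By Jensen's inequality, $\dist(0,F)\le E\xi\le B(s)^{1/2}$. By convexity, $\lambda F=\sigma F+(\lambda-\sigma)F$. Hence
\[
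\dist(u,\partial g(X\theta))\le\sigma\xi+(\lambda-\sigma)B(s)^{1/2}\qquad\text{for all }\lambda\ge\sigma .
\]
Both parts now follow from (\ref{basic}), (\ref{faces}) and (F4).

Finally, let $\mu=X\theta$, $\sigma=1$, $\lambda=2$ and $e=\hat\mu_g-\mu$. Let $\zeta$ be the point of $F$ nearest to $Z$. By (\ref{mono}), $\|e\|^2\le\ip{Z-2\zeta}e$. Thus $\ip Ze\le2\ip{Z-\zeta}e-\|e\|^2\le\xi^2$. This gives the bound on the degrees of freedom stated in Section \ref{remarks}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:random}]
Given (\ref{faces}), the argument is of the same type as that of \citet{toh14}. Construct $U$, $P$ and $A$ as above with $\Omega^{1/2}$ in place of $X$. We may write $X=G\Omega^{1/2}$ with $G$ standard normal. Then $\Omega^{1/2}\hat\theta$ minimizes $\|Y-Gv\|+h_P(v)$ over $v\in U$. With $F=F_P(\Omega^{1/2}\theta)$, the error $e=\Omega^{1/2}(\hat\theta-\theta)$ therefore satisfies
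\begin{equation}\label{sqrt}
\|u-Ge\|+h_F(e)\le\|u\|.
\end{equation}

Condition on $u$ and rotate $\R^n$ so that $u=(\|u\|,0,\dots,0)'$. Let $Z_1$ be the first row of $G$, and let $G_2$ consist of the other rows. Put
\[
\tau=\frac{\kappa}{\sqrt{n-2}},\qquad\alpha_1=\frac{1-\tau^2}{1+\tau^2},\qquad\alpha_2=\frac{2\tau}{1+\tau^2},
\]
so that $\alpha_1^2+\alpha_2^2=1$, and define
\[
M=\min_{v\in U,\ \|v\|=1}\big\{\alpha_2\|G_2v\|-\alpha_1\ip{Z_1}v+h_F(v)\big\}.
\]
By the Cauchy--Schwarz inequality, $\|u-Ge\|\ge\alpha_1(\|u\|-\ip{Z_1}e)+\alpha_2\|G_2e\|$. Hence (\ref{sqrt}) implies $M\|e\|\le(1-\alpha_1)\|u\|$.

Apply (F5) conditionally on $Z_1$. The two linear terms combine into one standard normal term, and $h_F(v)-\ip zv\ge-\dist(z,F)$ for unit vectors $v$. Since $E\chi_{n-1}\ge\sqrt{n-2}$, we get $EM\ge\alpha_2\sqrt{n-2}-B(s)^{1/2}$. Moreover, $M$ is a $1$-Lipschitz function of $G$. By (F4), with probability at least $1-e^{-t^2/2}$,
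\[
M\ge\alpha_2\sqrt{n-2}-\kappa=\kappa\alpha_1 .
\]
On this event $\|e\|\le(1-\alpha_1)\|u\|/(\kappa\alpha_1)=2\kappa\|u\|/(n-2-\kappa^2)$.
\end{proof}

For Theorems \ref{thm:combine} and \ref{thm:char} we let the points of the prior move before transporting the error distribution onto them. In the next two propositions the prior $(\mu_i,p_i)_{i\le N}$ is fixed, with all $p_i>0$.

\begin{proposition}\label{prop:couple}
Let $\rho>0$. There is a pair $(Z,I)$ with $Z\sim\gamma$ and $\Pr(I=i)=p_i$ that has the following properties, where
\[
b_i=E(Z\mid I=i),\qquad a_i=\mu_i-\rho b_i,\qquad\beta_\rho^2=\sum_ip_i\|b_i\|^2 .
\]
\begin{enumerate}
\item For some constants $c_i$, the index $I$ almost surely attains the maximum $\varphi(Z)$, where $\varphi(z)=\max_i(\ip z{a_i}-c_i)$.
\item $Z=T_I(Z_0)$, where the $T_i$ are proximal maps and $Z_0\sim\gamma$ is independent of $I$.
\item The vector $V=Z_0-Z+b_I$ satisfies $E(V\mid I)=0$ and
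\[
E\|V\|^2\le E\|\Id-DT_I(Z_0)\|_F^2\le\beta_\rho^2 .
\]
\item The conjugate $g$ of $\varphi$ satisfies $\sum_ip_iR(\hat\mu_g,\mu_i)\le(2+\rho^2)\beta_\rho^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $0<\varepsilon\le1$, minimize over $(a,c)$ the smooth function
\[
\varepsilon E\log\sum_i\exp\frac{\ip Z{a_i}-c_i}{\varepsilon}+\sum_ip_ic_i+\frac1{2\rho}\sum_ip_i\|a_i-\mu_i\|^2 .
\]
It is unchanged if a constant is added to all $c_i$, so we may assume $\min_ic_i=0$. The first term is then nonnegative. The value at $a_i=\mu_i$, $c=0$ is bounded in $\varepsilon$. Hence minimizers exist and are bounded in $\varepsilon$.

At a minimizer, let $\Pr(I=i\mid Z=z)$ be proportional to $\exp((\ip z{a_i}-c_i)/\varepsilon)$. The first-order conditions say that $\Pr(I=i)=p_i$ and $a_i=\mu_i-\rho E(Z\mid I=i)$. The function $z\mapsto\Pr(I=i\mid Z=z)$ is log-concave, so (F3) lets us realize $(Z,I)$ as in assertion 2. Also, $\varphi(Z)-\ip Z{a_I}+c_I$ is nonnegative with mean at most $N\varepsilon$, because $ye^{-y/\varepsilon}\le\varepsilon$ for $y\ge0$.

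The maps $T_i$ are nonexpansive and have bounded means. We can therefore let $\varepsilon\to0$ along a sequence on which $a$, $c$ and the $T_i$ converge. The limit has the required marginals and satisfies $a_i=\mu_i-\rho b_i$ and assertions 1 and 2.

The first inequality in assertion 3 is (F4), applied given $I$. The matrices $DT_i$ are symmetric with eigenvalues in $[0,1]$. Hence, again by (F4),
\[
n-\beta_\rho^2=E\|Z-b_I\|^2\le E\|DT_I\|_F^2\le E\tr DT_I .
\]
It follows that $E\|\Id-DT_I\|_F^2\le E\tr(\Id-DT_I)\le\beta_\rho^2$.

By assertion 1, $T_i(Z_0)\in\partial g(a_i)$ almost surely. Use (\ref{basic}) with $v=a_i$ and with $Z_0$ as the error vector. The average risk is at most
\[
\rho^2\beta_\rho^2+E\|Z_0-Z\|^2=\rho^2\beta_\rho^2+\beta_\rho^2+E\|V\|^2 ,
\]
and assertion 4 follows.
\end{proof}

\begin{proposition}\label{prop:beta}
Let $f_m$ be nonexpansive maps, suppose that $\sum_me^{-x_m}\le1$, and assign an index $m(i)$ to each $\mu_i$. Put
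\[
\bar R=\sum_ip_iR(f_{m(i)},\mu_i),\qquad\bar x=\sum_ip_ix_{m(i)} .
\]
Then, for $\rho=1/25$, we have $\beta_\rho^2\le27500\,\bar R+16\,\bar x$.
\end{proposition}

\begin{proof}
Use the pair from Proposition \ref{prop:couple}, and write $\beta=\beta_\rho$ and $r=\bar R^{1/2}/\rho$. Let $\omega=(1-\rho^2)^{1/2}$, so that $\rho/\omega\le1/20$. Let $G\sim\gamma$ be independent of everything else, and define the smooth nonexpansive maps
\[
\tilde f_m(y)=Ef_m(y+\omega G),\qquad\Psi_i(w)=\big(\tilde f_{m(i)}(\mu_i+\rho w)-\mu_i\big)/\rho .
\]
Put $W=Z-b_I=Z_0-V$. We abbreviate $\Psi=\Psi_I(W)$ and $D\Psi=(D\Psi_I)(W)$, and set
\[
\nu_0^2=E\|\Psi\|^2,\qquad\nu_1^2=E\|D\Psi\|_F^2 .
\]

\emph{Step 1: a change of variables.} The gradient $a(z)=\nabla\varphi(z)$ is locally constant on an open set of full measure, and $a(Z)=a_I$ almost surely. On this set put $y(z)=a(z)+\rho z$ and
\[
\Phi_m(z)=z-\frac{\tilde f_m(y(z))-a(z)}{2\rho}=\frac z2+\frac{y(z)-\tilde f_m(y(z))}{2\rho}.
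\]
The maps $y\mapsto y-\tilde f_m(y)$ and $z\mapsto a(z)$ are monotone. Therefore
\[
\ip{\Phi_m(z)-\Phi_m(z')}{y(z)-y(z')}\ge\frac\rho2\|z-z'\|^2 ,
\]
and $\Phi_m$ is injective. Its derivative is $\Id-\frac12D\tilde f_m(y(z))$, which has positive determinant. Define
\[
\Lambda_m(z)=\tfrac12\|z\|^2-\tfrac12\|\Phi_m(z)\|^2+\log\det D\Phi_m(z).
\]
By the change of variables formula, $Ee^{\Lambda_m(Z)}$ is the Gaussian measure of the range of $\Phi_m$, and so is at most one. Hence
\[
E\exp\big(\Lambda_{m(I)}(Z)-x_{m(I)}\big)\le\sum_me^{-x_m}\le1 .
\]
Jensen's inequality gives $E\Lambda_{m(I)}(Z)\le\bar x$.

Since $y(Z)=\mu_I+\rho W$, we have $\Phi_{m(I)}(Z)=Z-(b_I+\Psi)/2$. If a matrix $M$ has operator norm at most one, then $|\tr M^j|\le\|M\|_F^2$ for $j\ge2$. The power series of the logarithm thus gives
\[
\log\det(\Id-M/2)\ge-\tfrac12\tr M-\tfrac14\|M\|_F^2 .
\]
We also have $E\ip Z{b_I}=\beta^2$ and $\|b_I+\Psi\|^2\le2\|b_I\|^2+2\|\Psi\|^2$. Altogether,
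\begin{equation}\label{jac}
4\bar x\ge\beta^2-2\beta\nu_0+2E\big(\ip W\Psi-\tr D\Psi\big)-\nu_0^2-\nu_1^2 .
\end{equation}

\emph{Step 2: the middle term.} Given $I$, the vector $W$ is a nonexpansive function of $Z_0$. By (F4),
\begin{equation}\label{var}
E\|\Psi-E(\Psi\mid I)\|^2\le\nu_1^2 .
\end{equation}
Gaussian integration by parts gives $E\ip{Z_0}\Psi=E\tr(D\Psi\,DT_I)$. Using (\ref{var}) and assertion 3 of Proposition \ref{prop:couple}, we get
\begin{equation}\label{stein}
E\big(\ip W\Psi-\tr D\Psi\big)=-E\tr\big(D\Psi(\Id-DT_I)\big)-E\ip V\Psi\ge-2\beta\nu_1 .
\end{equation}

\emph{Step 3: bounds for $\nu_0$ and $\nu_1$.} Let $e_i(y)=f_{m(i)}(\mu_i+y)-\mu_i$. Then
\[
\Psi_i(w)=\rho^{-1}Ee_i(\rho w+\omega G),\qquad D\Psi_i(w)=\omega^{-1}E\big[e_i(\rho w+\omega G)G'\big].
\]
Bessel's inequality states that $\|E[\xi G']\|_F^2\le E\|\xi\|^2$ for every random vector $\xi$. Since $\rho Z_0+\omega G\sim\gamma$ and $e_i$ is nonexpansive, we obtain
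\[
E\|\Psi_I(Z_0)\|^2\le r^2,\qquad E\|D\Psi_I(Z_0)\|_F^2\le(r/20)^2,
\]
as well as $\|D\Psi_i(w)-D\Psi_i(\tilde w)\|_F\le\|w-\tilde w\|/20$. Hence
\begin{equation}\label{nu1}
\nu_1\le(r+\beta)/20 .
\end{equation}

Next fix $i$ and a unit vector $v$, and put $\psi=\ip v{\Psi_i}$. The Hessian of $\psi$ at $w$ is $(\rho/\omega)E[\xi G']$, where $\xi$ is the gradient of $\ip v{e_i}$ at $\rho w+\omega G$. As $\|\xi\|\le1$, this Hessian has Frobenius norm at most $1/20$. Conditionally on $I=i$,
\[
E\psi(Z_0)-E\psi(W)=\int_0^1E\ip{\nabla\psi(Z_0-tV)}V\,dt .
\]
Here $Z_0-tV=(1-t)Z_0+tW$ is a nonexpansive function of $Z_0$. By (F4), the covariance matrix of $\nabla\psi(Z_0-tV)$ has trace at most $1/400$. Since $V$ is centered, the integral is at most $E(\|V\|^2\mid I=i)^{1/2}/20$ in absolute value. This holds for every $v$, and so
\[
\big(E\|E(\Psi\mid I)\|^2\big)^{1/2}\le r+\beta/20 .
\]
Together with (\ref{var}) and (\ref{nu1}), this gives
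\begin{equation}\label{nu0}
\nu_0\le1.05\,r+0.1\,\beta .
\end{equation}

Inserting (\ref{stein})--(\ref{nu0}) into (\ref{jac}), we find
\[
4\bar x\ge\tfrac12\beta^2-3\beta r-2r^2\ge\tfrac14\beta^2-11r^2 .
\]
Since $44r^2=27500\,\bar R$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:combine}]
The infimum over $m$ is attained, since only finitely many $x_m$ lie below any given bound. Given a finitely supported prior, let $m(i)$ attain it at $\mu_i$. By Propositions \ref{prop:couple} and \ref{prop:beta}, some convex penalty has average risk at most $3\beta_{1/25}^2\le10^5(\bar R+\bar x)$. Now apply Proposition \ref{prop:minimax}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $m$ consist of a set of $s$ rows and a set of $s$ columns, where $1\le s\le p$. Put $x_m=2s\log(ep/s)+s$, so that $\sum_me^{-x_m}\le1$. Let $g_m$ be $3\sqrt s$ times the nuclear norm on matrices supported in this block, and infinite elsewhere.

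Let $\mu$ have rank at most $r$ and be supported in the block. Within the block, the subgradients of the nuclear norm at $\mu$ are the matrices $\mu_0+M$. Here $\mu_0$ arises from $\mu$ by replacing the nonzero singular values with ones, and $M$ is any matrix of operator norm at most one whose row and column spaces are orthogonal to those of $\mu$. These $M$ span a subspace of codimension at most $2rs$. With $G$ a standard normal $s\times s$ matrix, it follows that
\[
\delta(\partial g_m(\mu))^2\le2rs+9rs+s\,E\big(\|G\|_{\mathrm{op}}-3\sqrt s\big)_+^2\le11rs+2 .
\]
The last step uses $E\|G\|_{\mathrm{op}}\le2\sqrt s$ and (F4), which bound the expectation by $2e^{-s/2}$.

By (\ref{basic}), Theorem \ref{thm:combine} and Proposition \ref{prop:ray}, there is a closed convex set $K$ with $\delta(F_K(\mu))^2\le C(11rs+2+x_m)$ for all such $m$, $r$ and $\mu$. The case $r=s=p$ shows that $h_K$ is finite. Symmetrize $K$ as in the proof of Theorem \ref{thm:lasso}, and add the Euclidean unit ball. This increases the bounds on $\delta$ by at most one and makes $h_K$ a norm, which we take as $\|\cdot\|_\circ$.

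Part 1 follows from (\ref{basic}). In part 2, let $\mu+e$ be consistent with the observations and have norm at most that of $\mu$. Then $e$ satisfies (\ref{sqrt}) with $u=0$ and $F=F_K(\mu)$. The proof of Theorem \ref{thm:random} shows that this forces $e=0$ with the stated probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $K$ be as in Proposition \ref{prop:ray}, and let $\Pi_m$ be the orthogonal projection onto $V_m$. Since $\delta(F_K(v))^2\le Q$ on $V_m$, the restriction of $h_K$ to $V_m$ is finite. It is therefore differentiable at a dense set of unit vectors $v$. At such a $v$, all points of $F_K(v)$ have the same projection $\zeta$ onto $V_m$, namely the gradient of this restriction. Hence
\[
Q\ge E\|\Pi_mZ-\zeta\|^2=d+\|\zeta\|^2\ge d+h_K(v)^2 .
\]
Thus $Q\ge d$, and $\|\Pi_mz\|\le\sqrt{Q-d}$ for all $z\in K$. By orthogonality,
\[
\dist(Z,K)^2\ge\sum_m\big(\|\Pi_mZ\|-\sqrt{Q-d}\big)_+^2 .
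\]
Since $\delta(K)^2=\delta(F_K(0))^2\le Q$, we obtain (\ref{lower}).

For the consequences fix $\varepsilon\in(0,1)$. In case 1, if $Q\le(2-\varepsilon)d$, then the right-hand side of (\ref{lower}) is at least of order $Nd$, a contradiction.

In the other two cases, bound the expectation from below by $\Pr(\chi_d>\sqrt{Q-d}+1)$. In case 2, if $Q\le2d+2(1-\varepsilon)\sqrt{dx}$, this probability is at least $\exp(-(1-\varepsilon+o(1))^2x)$, by moderate deviations for the chi-square distribution. In case 3, if $Q\le2(1-\varepsilon)x$, it is at least $\exp(-(1-\varepsilon+o(1))x)$, because $\chi_d$ is stochastically larger than $\chi_1$. In both cases the right-hand side of (\ref{lower}) eventually exceeds $e^{\varepsilon x/2}$, which in turn exceeds $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Fix a finitely supported prior. Let $\mathcal B$ be the convex set of attainable biases $(b_i)$, with the inner product $\sum_ip_i\ip{b_i}{\tilde b_i}$. Let $b^{\rho}\in\mathcal B$ and $a_i=\mu_i-\rho b_i^\rho$ be as in Proposition \ref{prop:couple}. Every $\tilde b\in\mathcal B$ satisfies
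\[
\sum_ip_i\big(\ip{\tilde b_i}{a_i}-c_i\big)\le E\varphi(Z),
\]
with equality for $b^\rho$. Hence
\begin{equation}\label{vi}
\sum_ip_i\ip{\mu_i-\rho b_i^\rho}{\tilde b_i-b_i^\rho}\le0\qquad\text{for all }\tilde b\in\mathcal B .
\end{equation}
For $\rho=1$ this says that $b^1$ is the unique point of $\mathcal B$ nearest to $(\mu_i)$. Thus $b^1=b^*$, and $\mathcal S(\Theta)$ is the supremum of $\beta_1^2$ over all priors. The upper bound now follows from assertion 4 of Proposition \ref{prop:couple} and from Proposition \ref{prop:minimax}.

For the lower bound let $\rho=1/25$. Adding the inequalities (\ref{vi}) for $b^1$ and $b^\rho$, each tested against the other, gives
\[
\sum_ip_i\ip{b_i^1-\rho b_i^\rho}{b_i^1-b_i^\rho}\le0 .
\]
By the Cauchy--Schwarz inequality, $(\beta_1-\rho\beta_\rho)(\beta_1-\beta_\rho)\le0$, and so $\beta_1\le\beta_\rho$. Proposition \ref{prop:beta}, applied to a single nonexpansive $f$ with weight zero, yields $\beta_1^2\le27500\sup_{\mu\in\Theta}R(f,\mu)$. Taking the supremum over priors completes the proof.
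\end{proof}

\end{document}
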